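\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\an}{^{\mathrm{an}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\title{Non-affine algebraic structures on $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

A complex algebraic variety $X$ determines a complex space $X\an$. If $X$
is affine, then $X\an$ is Stein. The converse fails: Serre found an
$\A^1$-bundle over an elliptic curve which has only constant regular
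functions and is biholomorphic to $\C^*\times\C^*$, see \cite[VI.3]{Ha}.

Examples of this kind play a central part in Brenner's dissertation
\cite{Br}, which asks how far affineness can be recognized geometrically.
The criterion examined there is superheight one: the complement of the open
set should have codimension at most one after every noetherian change of
rings. Stein open subsets of affine varieties pass this test, and a cone
over Serre's surface passes it without being affine \cite[4.3]{Br}. Such
examples inherit nontrivial topology from the elliptic curve. They leave
open what happens for the simplest Stein manifold, and we are led to two
questions.

\medskip\noindent
1) If an algebraic variety is biholomorphic to $\C^n$, is it isomorphic to
$\A^n$? Is it at least affine?

\smallskip\noindent
This belongs to the problem of describing the compactifications of $\C^n$,
which goes back to Hirzebruch \cite{Hi}. For $n\le 2$ the answer is yes, see
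Ramanujam \cite{Ra} and Morrow \cite{Mo}. For $n\ge3$ there are many
varieties which are diffeomorphic but not isomorphic to $\A^n$, see
Zaidenberg's survey \cite{Za}. We know of no earlier example which has been
shown to be biholomorphic to $\C^n$.

\medskip\noindent
2) If an algebraic action of the additive group on $\A^n$ is a translation
in suitable holomorphic coordinates, is it a translation in suitable
polynomial coordinates?

\medskip
We answer both questions negatively. In fact the algebraic structures on
$\C^n$ have moduli.

\begin{main}
For every $n\ge 6$ and every complex elliptic curve $E$ there is a smooth,
rational, quasi-affine variety $X_{n,E}$ with the following properties.
\begin{enumerate}
\item[\rm(1)] $X_{n,E}$ is biholomorphic to $\C^n$.
\item[\rm(2)] $X_{n,E}$ is not affine, and its ring of regular functions is
not finitely generated.
\item[\rm(3)] If $X_{n,E}\cong X_{n,E'}$ as varieties, then $E\cong E'$.
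\end{enumerate}
\end{main}

The varieties are explicit. Present $E$ as the double cover of $\PP^1$
branched at the zeros of a binary quartic $F$. On $\A^6$, with coordinates
$x,y,s,t,a,b$, put $z=1+x^{11}t-y^{11}s$ and consider the vector field
\[
\delta=x^{11}\frac{\partial}{\partial s}+y^{11}\frac{\partial}{\partial t}
+\bigl(z^2-F(x,y)\bigr)\frac{\partial}{\partial a}
+z\,x^{10}y^{10}\frac{\partial}{\partial b}.
\]
Its orbit space is a smooth variety $Y$ of dimension five, and
$X_{n,E}=Y\times\A^{n-5}$.

The construction joins two known ideas. The first is the passage from
Serre's surface to a quasi-affine cone, for which see Neeman \cite{Ne} and
\cite[4.3]{Br}. The second is Winkelmann's device \cite{Wi} of making an
action free by means of a coefficient that equals $1$ where the other
coefficients vanish. Winkelmann's quotient, and the non-affine quotients
which Asok and Doran \cite{AD} obtained by generalizing it, are complements
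of subsets of codimension at least two in affine varieties. They are
therefore not Stein. Our coefficients are chosen so that, near the points
missing from it, $Y$ maps holomorphically to the cone over Serre's surface.
This makes $Y$ Stein, and the bundle $\C^6\to Y\an$ is then holomorphically
trivial.

\medskip
Section 1 constructs $Y$. In Section 2 we prove that $Y$ is Stein (2.3.1)
and deduce (1). Section 3 determines the divisors outside the variety along
which no regular function has a pole (3.2.1). This gives (2), and a volume
form singles out one of these divisors, from which $E$ can be read off
(3.3.2). Section 4 draws consequences. It also shows that every algebraic
structure on $\C^n$ is quasi-affine, so that the behaviour of Serre's
surface itself cannot occur.

Our examples do not decide whether an \emph{affine} variety biholomorphic to
$\C^n$ is isomorphic to $\A^n$, and the dimensions $3,4,5$ are not covered.
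These questions are listed at the end.

Varieties are integral, separated and of finite type over $\C$. For a regular
function $f$ on $X$, the open set where $f\neq0$ is written $X_f$.

\section{A quotient of six-dimensional affine space}

We fix a binary quartic $F(x,y)$ with four distinct zeros in $\PP^1$ and let
$E$ be the elliptic curve $z^2=F(x,y)$ in $\PP(1,1,2)$. Every elliptic curve
arises in this way. This section constructs the quotient and describes an
open part of it by equations.

\subsection{The action and its orbit space}

In $P=\C[x,y,s,t,a,b]$ put
\[
h=x^{11}t-y^{11}s,\qquad z=1+h,\qquad g=z^2-F(x,y).
\]
The derivation $\delta$ of the introduction annihilates $x$, $y$ and $h$,
hence all of its own coefficients. Its flow is the action of $\mathbf G_a$
given by
\[
\lambda\cdot(x,y,s,t,a,b)=
(x,\ y,\ s+\lambda x^{11},\ t+\lambda y^{11},\ a+\lambda g,\
b+\lambda zx^{10}y^{10}).
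\]
Let $R=\ker\delta$ and define
\[
Y=Y_F:=D(x)\cup D(y)\cup D(g)\subseteq\Spec R .
\]

\begin{prop}\label{quot}
$Y$ is a smooth, rational, quasi-affine variety of dimension five with
$\Gamma(Y,\OO_Y)=R$. The inclusion $R\subset P$ defines a Zariski locally
trivial principal $\mathbf G_a$-bundle $\pi:\A^6\to Y$.
\end{prop}

\begin{proof}
At a point of $\A^6$ with $x=y=0$ we have $h=0$ and $g=1$. So the invariant
functions $x,y,g$ have no common zero, and $\A^6\to\Spec R$ factors through
$Y$.

For $f=x,y,g$ put $\theta=s/x^{11}$, $t/y^{11}$, $a/g$ respectively. Then
$\theta\in P_f$ and $\theta(\lambda\cdot p)=\theta(p)+\lambda$. Hence
$\A^6_f$ is equivariantly the product of $\mathbf G_a$ with the smooth affine
variety $\{\theta=0\}$, and the latter is $\Spec R_f$. This gives the bundle
structure and shows that $Y$ is a smooth variety of dimension five whose
functions are the invariant polynomials. It is quasi-affine as an open subset
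of $\Spec R$. Restriction to $s=0$ identifies $R_x$ with
$\C[x^{\pm1},y,t,a,b]$, so $Y$ is rational.
\end{proof}

\subsection{Equations}

The polynomials
\begin{align*}
p_1&=x^{11}a-gs, & p_2&=xb-zy^{10}s,\\
q_1&=y^{11}a-gt, & q_2&=yb-zx^{10}t
\end{align*}
are invariant, and they satisfy $y^{11}p_1-x^{11}q_1=gh$ and $yp_2-xq_2=zh$.
We introduce the elements
\[
\alpha=-q_1/h,\qquad \beta=p_1/h,\qquad u=-q_2/h,\qquad v=p_2/h
\]
of $R_h$. The two relations become
\begin{equation}\label{rel}
z^2=F(x,y)+\alpha x^{11}+\beta y^{11},\qquad z=xu+yv .
\end{equation}

\begin{lem}\label{chart}
The functions $x,y,z,\alpha,\beta,u,v$ identify $Y_h$ with the locally closed
subvariety of $\A^7$ given by \eqref{rel}, $(x,y)\ne(0,0)$ and $z\neq1$.
\end{lem}

\begin{proof}
Since $h$ vanishes where $x=y=0$, it is enough to check this where $x\neq0$
and where $y\neq 0$. On $Y_x=\{s=0\}$ we have
\begin{equation}\label{slice}
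h=x^{11}t,\qquad h\beta=x^{11}a,\qquad hv=xb .
\end{equation}
Thus $x,y,z,\beta,v$ are coordinates on $Y_{hx}$, subject only to $x\ne0$ and
$z\neq1$. They are also coordinates on the part $x\neq0$ of the subvariety,
because \eqref{rel} can be solved there for $\alpha$ and $u$. Where $y\ne0$
one uses $x,y,z,\alpha,u$ in the same way.
\end{proof}

The rings $R_x,R_y,R_g$ are finitely generated. We can therefore choose a
finitely generated subalgebra $A\subseteq R$ which contains
$x,y,h,p_1,q_1,p_2,q_2$ and satisfies $A_f=R_f$ for $f=x,y,g$. Then $Y$ is
open in the affine variety $V=\Spec A$, with complement
\[
\Sigma=\{x=y=g=0\}=\{x=y=z=0\}.
\]
On $\Sigma$ we have $h=-1$. The functions $\alpha,\beta,u,v$ are regular on
the neighbourhood $V_h$ of $\Sigma$, and \eqref{rel} holds there.

\section{The quotient is Stein}

For $\alpha=\beta=0$ the equations \eqref{rel} describe a cone over Serre's
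surface. We show that near $\Sigma$ the terms with $\alpha$ and $\beta$ can be
removed holomorphically. An exhaustion function of the cone then yields one
of $Y$.

\subsection{The cone over Serre's surface}

Let $S\to E$ be the principal $\mathbf G_a$-bundle with fibre coordinates
$\tau$ over $x\neq0$ and $\tau'$ over $y\ne0$, glued by
\[
\tau-\tau'=\frac{z}{xy}.
\]
Further let
\[
U=\{(x,y,u,v)\in\C^4:\ (x,y)\neq(0,0),\ (xu+yv)^2=F(x,y)\}.
\]
The following lemma is the known example recalled in the introduction.

\begin{lem}\label{cone}
$U$ is a Stein manifold.
\end{lem}

\begin{proof}
The direct image of $\OO_E$ on $\PP^1$ is $\OO\oplus z\,\OO(-2)$, and the
cocycle $1/(xy)$ generates $H^1(\PP^1,\OO(-2))$. So $S$ is given by a nonzero
class in the one-dimensional space $H^1(E,\OO_E)=H^1(E\an,\OO)$. Any two
nonzero classes give biholomorphic total spaces, as one sees by rescaling the
fibre coordinate.

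Write $E\an=\C/\Lambda$ and consider the principal $\C$-bundle
\[
\C^2/\{(\lambda,\bar\lambda):\lambda\in\Lambda\}\longrightarrow\C/\Lambda .
\]
The subgroup by which we divide is generated by a complex basis of $\C^2$, so
the total space is $\C^*\times\C^*$. It contains no compact curve, so the
bundle is nontrivial. Hence $S\an\cong\C^*\times\C^*$.

The formulas $z=xu+yv$, $\tau=v/x$, $\tau'=-u/y$ define a map $U\to S$. It is
a principal $\C^*$-bundle for the action by scalar multiplication on $\C^4$.
A principal $\C^*$-bundle over a Stein manifold is Stein \cite{MM}.
\end{proof}

\subsection{Two analytic lemmas}

We regard $w=(x,y)$ as a column vector. The first lemma is an instance of
Tougeron's implicit function theorem \cite[III.3]{To}. We include the proof
because the solution is needed for all values of $\alpha$ and $\beta$.

\begin{lem}\label{tougeron}
There are an open neighbourhood $\Omega_0$ of $\{0\}\times\C^2$ in
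$\C^2\times\C^2$ and a holomorphic map $M:\Omega_0\to \mathrm{GL}_2(\C)$ with
\[
F\bigl(M(w,\alpha,\beta)\,w\bigr)=F(w)+\alpha x^{11}+\beta y^{11}.
\]
\end{lem}

\begin{proof}
The two partial derivatives of $F$ are coprime cubics, so the ideal $J$ which
they generate contains all forms of degree five. Hence $x^{11}\in xJ^2$ and
$y^{11}\in yJ^2$. We can thus write
\[
\alpha x^{11}+\beta y^{11}=(\nabla F)^T\,c\,\nabla F
\]
with a polynomial $2\times2$ matrix $c=c(w,\alpha,\beta)$ which vanishes for
$w=0$. Taylor's formula gives a polynomial matrix $H$ with
\[
F(w+\xi)=F(w)+(\nabla F)^T\xi+\xi^TH(w,\xi)\,\xi .
\]
We substitute $\xi=\Xi\,\nabla F$ with an unknown $2\times2$ matrix $\Xi$.
Then $F(w+\xi)$ has the required value as soon as
\[
\Xi+\Xi^T\,H(w,\Xi\,\nabla F)\,\Xi=c .
\]
The derivative of the left side with respect to $\Xi$ at $\Xi=0$ is the
identity. Treating the entries of $c$ as independent variables, we obtain a
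holomorphic solution $\Xi(w,c)$ on a neighbourhood of $(0,0)$. Let $\Omega_0$
be the inverse image of this neighbourhood under
$(w,\alpha,\beta)\mapsto(w,c(w,\alpha,\beta))$. It contains
$\{0\}\times\C^2$.

By Euler's formula $\nabla F=\frac13\,\mathrm{Hess}(F)\,w$. So $w+\xi=Mw$ with
$M=1+\frac13\,\Xi\,\mathrm{Hess}(F)$. This matrix is the identity for $w=0$,
and we shrink $\Omega_0$ to the set where it is invertible.
\end{proof}

We use the solution of the Levi problem in the following form: a complex
manifold with a continuous, strictly plurisubharmonic exhaustion function is
Stein \cite{Na}.

\begin{lem}\label{patch}
Let $Z\subseteq\C^m$ be a closed analytic set and $Z_0\subset Z$ a closed
subset such that $Z- Z_0$ is a manifold. Suppose that there are an open
neighbourhood $\Omega$ of $Z_0$ in $Z$ and a continuous plurisubharmonic
function $\rho$ on $\Omega- Z_0$ which tends to $+\infty$ at every point of
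$Z_0$. Then $Z- Z_0$ is Stein.
\end{lem}

\begin{proof}
Choose an open neighbourhood $\Omega'$ of $Z_0$ whose closure in $Z$ lies in
$\Omega$. Its boundary $\Gamma$ is closed in $Z$ and contained in
$\Omega- Z_0$. Hence $\rho$ is bounded on bounded subsets of $\Gamma$. There
is therefore a smooth, convex, increasing function $\chi\geq0$ with
$\chi(\|p\|^2)>\rho(p)$ for all $p\in\Gamma$. Put
\[
\psi(p)=
\begin{cases}
\max\{\rho(p),\chi(\|p\|^2)\}& \text{for } p\in\Omega'- Z_0,\\
\chi(\|p\|^2)& \text{for } p\in Z-\Omega'.
\end{cases}
\]
In a neighbourhood of $\Gamma$ we have $\psi=\chi(\|p\|^2)$. So $\psi$ is
continuous and plurisubharmonic, and $\psi+\|p\|^2$ is strictly
plurisubharmonic. Its sublevel sets are bounded. They are closed in $Z$,
because $\psi$ tends to $+\infty$ at $Z_0$. Thus they are compact.
\end{proof}

\subsection{The biholomorphism}

\begin{thm}\label{stein}
$Y\an$ is a Stein manifold.
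\end{thm}

\begin{proof}
Let $\Omega\subseteq V\an$ be the set of points with $h\neq0$ and
$(w,\alpha,\beta)\in\Omega_0$. It is an open neighbourhood of $\Sigma$. By the
second equation in \eqref{rel}, a point of $\Omega$ lies in $\Sigma$ exactly
when $w=0$. With $M=M(w,\alpha,\beta)$ from Lemma \ref{tougeron} we define a
holomorphic map
\[
r:\Omega\longrightarrow\C^2\times\C^2,\qquad
r=\Bigl(Mw,\ (M^T)^{-1}\tbinom{u}{v}\Bigr).
\]
Write its components as $(x',y',u',v')$. Then \eqref{rel} and Lemma
\ref{tougeron} give
\[
(x'u'+y'v')^2=(xu+yv)^2=z^2=F(w)+\alpha x^{11}+\beta y^{11}=F(x',y').
\]
Since $M$ is invertible, $r$ maps $\Omega-\Sigma$ into $U$, and it maps
$\Sigma$ into the plane $x'=y'=0$, which is disjoint from $U$.

By Lemma \ref{cone} there is a smooth plurisubharmonic exhaustion function
$\rho_U$ on $U$. If a sequence in $\Omega-\Sigma$ converges to a point of
$\Sigma$, then its image converges in $\C^4$ to a point outside $U$. The image
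therefore leaves every compact subset of $U$. So $\rho_U\circ r$ tends to
$+\infty$ at every point of $\Sigma$, and Lemma \ref{patch} applies to
$Y=V-\Sigma$.
\end{proof}

\begin{cor}\label{biholo}
There is a biholomorphism $\C^6\cong Y\an\times\C$ which carries the flow of
$\delta$ to translation in the second factor. For every $n\ge6$ the variety
$Y\times\A^{n-5}$ is biholomorphic to $\C^n$.
\end{cor}

\begin{proof}
The holomorphic principal $\C$-bundle $\pi:\C^6\to Y\an$ is classified by an
element of $H^1(Y\an,\OO)$. This group is zero by Cartan's Theorem B.
\end{proof}

\section{Divisors along which no function has a pole}

In this section $X=Y\times\A^k$ with $k\ge0$. We attach a divisor to $X_h$
and show that all regular functions extend over it. We then characterize this
divisor in terms of the variety $X$ alone.

\subsection{A partial compactification}

Let $T$ be the product of the blow-up of the $(x,y)$-plane at the origin with
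the space $\A^{2+k}$ whose coordinates are $\alpha,\beta$ and those of $\A^k$.
Let $T_0$ be the exceptional divisor. We call the two standard charts of $T$
the first and the second chart. In the first, $y=x\sigma$ and $T_0=\{x=0\}$.

We define a double cover $\varphi:B\to T$ by adjoining $\zeta=z/x^2$ over the
first chart and $z/y^2$ over the second, subject to the first equation in
\eqref{rel}. Over the first chart it reads
\begin{equation}\label{cover}
\zeta^2=F(1,\sigma)+x^7(\alpha+\beta\sigma^{11}).
\end{equation}
We have $\varphi_*\OO_B\cong\OO_T\oplus\OO_T(2T_0)$, and
$B_0=\varphi^{-1}(T_0)$ is $E\times\A^{2+k}$. Since $B_0$ is a smooth Cartier
divisor, $B$ is smooth along it. Off $B_0$ the equation can be solved for
$\alpha$ or for $\beta$. So $B$ is a smooth variety. The restriction of
$\OO_B(-B_0)$ to $B_0$ is the pull-back of the line bundle $L$ of degree two
on $E$ which comes from $\OO_{\PP^1}(1)$.

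The function $z/(xy)=\zeta/\sigma$ is regular over the intersection of the two
charts. The gluing $\tau-\tau'=z/(xy)$ therefore defines a principal
$\mathbf G_a$-bundle $W\to B$. The inverse image of $B_0$ is the smooth prime
divisor
\[
W_0=S\times\A^{2+k},
\]
on which $z$ vanishes. Let $W^\circ=\{z\ne1\}\subset W$. By Lemma \ref{chart},
the formulas $\tau=v/x$ and $\tau'=-u/y$ give an isomorphism
\begin{equation}\label{open}
X_h\cong W^\circ- W_0 .
\end{equation}

\begin{lem}\label{extend}
Every regular function on $X_h$ extends to $W^\circ$.
\end{lem}

\begin{proof}
A function with a pole of order $m>0$ along $W_0$ defines a nonzero section of
$\OO(mW_0)|_{W_0}$. Restricting it to a suitable copy of $S$, we obtain a
nonzero section of the pull-back of $L^{-m}$ to $S$. Locally over $E$ this
section is a polynomial in the fibre coordinate. The fibre coordinates differ
by translations, so the coefficients of highest degree glue to a nonzero
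section of $L^{-m}$ on $E$. This is impossible, because $L^{-m}$ has negative
degree.
\end{proof}

\begin{lem}\label{many}
For every $j\geq0$ there is a regular function $f_j$ on $W$ which over the
first chart has the form
\[
f_j=x\,(\tau^j+c_1\tau^{j-1}+\dots+c_j),
\]
with $c_i$ regular on the part of $B$ over that chart. The same holds for the
second chart, with $y$ and $\tau'$.
\end{lem}

\begin{proof}
The group $H^1(T,\OO_T(mT_0))$ is a direct sum of copies of the groups
$H^1(\PP^1,\OO(i))$ with $i\ge -m$. It vanishes for $m\le1$. Since
$\varphi_*\OO_B(-B_0)\cong\OO_T(-T_0)\oplus\OO_T(T_0)$, we get
$H^1(B,\OO_B(-B_0))=0$.

Let $\mathcal A_j$ be the sheaf on $B$ of functions on $W$ of degree at most
$j$ in the fibre coordinate, with $\mathcal A_{-1}=0$. Taking the coefficient
of degree $j$ gives exact sequences
\[
0\longrightarrow\mathcal A_{j-1}(-B_0)\longrightarrow\mathcal A_j(-B_0)
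\longrightarrow\OO_B(-B_0)\longrightarrow0 .
\]
By induction $H^1(B,\mathcal A_{j-1}(-B_0))=0$ for all $j$. So the global
sections $x$ and $y$ of $\OO_B(-B_0)$ lift to $\mathcal A_j(-B_0)$. They
generate $\OO_B(-B_0)$ over the first and the second chart respectively, and
the lifts have the stated form.
\end{proof}

\subsection{Non-affineness}

By a divisorial valuation we mean the order of vanishing along a prime divisor
on some normal birational model.

\begin{defn}
For a variety $Z$ let $\mathcal V(Z)$ be the set of divisorial valuations of
its function field which are nonnegative on $\Gamma(Z,\OO_Z)$ and have no
centre on $Z$.
\end{defn}

This set depends only on the variety $Z$. It is empty if $Z$ is affine.

\begin{prop}\label{vals}
$\mathcal V(X)$ consists of the divisorial valuations which have a centre on
$W$ contained in $W_0$.
\end{prop}

\begin{proof}
Let $\nu$ have its centre in $W_0$. It is nonnegative on $\Gamma(X,\OO_X)$ by
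Lemma \ref{extend}. It is positive on $x$, $y$ and $g$, so it has no centre on
$X=X_x\cup X_y\cup X_g$.

Conversely let $\nu\in\mathcal V(X)$. If $\nu(f)=0$ for some $f\in\{x,y,g\}$,
then $\nu$ is nonnegative on $\Gamma(X,\OO_X)_f$ and has a centre on the affine
set $X_f$. So $\nu$ is positive on $x,y,g$. It follows that $\nu(z)>0$ and
$\nu(h)=0$. Hence $\nu$ is nonnegative on
$\Gamma(X_h,\OO_X)=\Gamma(X,\OO_X)_h$, and in particular on $\alpha$ and
$\beta$.

The variety $B$ is proper over $\A^2\times\A^{2+k}$. So $\nu$ has a centre on
$B$, and this centre lies in $B_0$. By symmetry we may assume that its generic
point lies over the first chart. If $\nu(\tau)<0$, then the functions of Lemma
\ref{many} satisfy
\[
\nu(f_j)=\nu(x)+j\,\nu(\tau)<0
\]
for large $j$. This is impossible, since they are regular on $X_h$. Thus
$\nu(\tau)\ge0$, and $\nu$ has a centre on $W$ contained in $W_0$.
\end{proof}

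\begin{thm}\label{nonaffine}
$X$ is not affine, and $\Gamma(X,\OO_X)$ is not finitely generated.
\end{thm}

\begin{proof}
The valuation $\nu_0=\mathrm{ord}_{W_0}$ belongs to $\mathcal V(X)$, so $X$ is
not affine. A quasi-affine variety which is Stein and has a finitely generated
ring of regular functions is affine, see \cite{Ne} or
\cite[Korollar 4.3.2]{Br}. The second assertion therefore follows from Theorem
\ref{stein}.
\end{proof}

\subsection{Recovering the elliptic curve}

The flow of $\delta$ preserves the form
$dx\wedge dy\wedge ds\wedge dt\wedge da\wedge db$. Its contraction with
$\delta$ descends to a nowhere vanishing regular $5$-form on $Y$. Multiplying
by the standard volume form $\eta$ of $\A^k$, we obtain a nowhere vanishing
regular form $\omega$ of top degree on $X$. The ring $\Gamma(X,\OO_X)$ is a
subring of a polynomial ring, so its units are constant. Hence $X$ determines
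$\omega$ up to a constant factor.

\begin{lem}\label{pole}
$\nu_0$ is the only element of $\mathcal V(X)$ along which $\omega$ has a pole.
\end{lem}

\begin{proof}
On $X_x$ we have
$\omega=\pm x^{11}\,dx\wedge dy\wedge dt\wedge da\wedge db\wedge\eta$. By
\eqref{slice} this equals
\[
\pm h^2x^{-12}\,dx\wedge dy\wedge dz\wedge d\beta\wedge dv\wedge\eta .
\]
Substitute $y=x\sigma$, $z=x^2\zeta$ and $v=x\tau$. By \eqref{cover} we have
$2\zeta\,d\zeta\equiv x^7d\alpha$ modulo $dx,d\sigma,d\beta$. This gives
\[
\omega=\pm h^2\,\frac{dx}{x}\wedge\frac{d\sigma}{2\zeta}\wedge d\alpha\wedge
d\beta\wedge d\tau\wedge\eta .
\]
So $\omega$ has a simple pole along $W_0$. By \eqref{open} it has no other
poles and no zeros on $W^\circ$.

Let $\nu\in\mathcal V(X)$ be different from $\nu_0$. By Proposition \ref{vals}
its centre is a proper subvariety of $W_0$. At a general point of the centre
choose local coordinates $x_1,\dots,x_{5+k}$ on $W$ such that $W_0=\{x_1=0\}$
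and $x_2$ vanishes on the centre. Up to a unit, $\omega$ is
\[
x_2\cdot\frac{dx_1}{x_1}\wedge\frac{dx_2}{x_2}\wedge dx_3\wedge\dots\wedge
dx_{5+k}.
\]
The second factor is a wedge product of logarithmic and regular forms, so it
has at most a simple pole along $\nu$. Since $\nu(x_2)\ge1$, the form $\omega$
has no pole along $\nu$.
\end{proof}

\begin{thm}\label{moduli}
Let $F$ and $F'$ be quartics with elliptic curves $E$ and $E'$. If
$Y_F\times\A^k\cong Y_{F'}\times\A^k$, then $E\cong E'$.
\end{thm}

\begin{proof}
By Lemma \ref{pole} an isomorphism matches the two valuations $\nu_0$ and so
induces an isomorphism of their residue fields over $\C$. The residue field of
$\nu_0$ is the function field of $W_0$, which is birational to
$E\times\A^{3+k}$. Thus $E\times\A^{3+k}$ and $E'\times\A^{3+k}$ are
birational. Every rational map from an affine space to an elliptic curve is
constant. The birational map and its inverse therefore descend to mutually
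inverse maps between $E$ and $E'$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Choose a quartic $F$ for $E$ and put $X_{n,E}=Y_F\times\A^{n-5}$. This variety
is smooth, rational and quasi-affine by Proposition \ref{quot}. Statements
(1), (2) and (3) are \ref{biholo}, \ref{nonaffine} and \ref{moduli}.
\end{proof}

\section{Consequences}

We return to the second question of the introduction and then place the
examples among all algebraic structures on $\C^n$.

\subsection{Holomorphic and algebraic translations}

\begin{cor}
The polynomial automorphism $\exp\delta$ of $\C^6$ is conjugate to a
translation by a holomorphic automorphism, but not by a polynomial
automorphism. The same holds for the whole flow of $\delta$. Flows belonging
to non-isomorphic elliptic curves are not conjugate by a polynomial
automorphism.
\end{cor}

Here a \emph{translation} on a space means the map
$(p,\lambda)\mapsto(p,\lambda+1)$, or its flow, with respect to some
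decomposition of that space as a product $N\times\C$ in the category
considered. We do not assert that $N$ is an affine space.

\begin{proof}
The holomorphic statement is Corollary \ref{biholo}. Suppose that there is a
polynomial $f$ with $f\circ\exp\delta=f+1$. For each $p$ the polynomial
$f(\lambda\cdot p)-f(p)-\lambda$ in $\lambda$ vanishes at all integers, hence
identically. Then $Y$ is isomorphic to the affine variety $\{f=0\}$, contrary
to Theorem \ref{nonaffine}. Conjugate flows have isomorphic orbit spaces, so
the last statement follows from Theorem \ref{moduli}.
\end{proof}

With one more variable we obtain a translation in the literal sense of
question 2.

\begin{cor}
Let the flow of $\delta$ act on $\C^7=\C^6\times\C$, trivially on the last
factor. There are global holomorphic coordinates $\xi_1,\dots,\xi_7$ in which
$\delta=\partial/\partial\xi_1$. There are no such polynomial coordinates.
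\end{cor}

\begin{proof}
By Corollary \ref{biholo}, $\C^7$ is equivariantly biholomorphic to
$\C\times(Y\an\times\C)$, with the action by translation on the first factor.
By the same corollary the second factor is biholomorphic to $\C^6$. Polynomial
coordinates of this kind would make the orbit space $Y\times\A^1$ affine.
\end{proof}

\begin{rem}
By Theorem \ref{nonaffine} the kernel of $\delta$ is not finitely generated.
Locally nilpotent derivations with this property are well known, see Roberts
\cite{Ro} and Daigle and Freudenburg \cite{DF}. The corollary shows that such
a derivation can be a coordinate vector field holomorphically.
\end{rem}

\subsection{Arbitrary algebraic structures on $\C^n$}

The following proposition combines standard facts. It shows that a non-affine
structure on $\C^n$ has to be of the kind we have constructed.

\begin{prop}
Let $Z$ be a variety with $Z\an\cong\C^n$. Then $Z$ is quasi-affine. It is
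affine if and only if $\Gamma(Z,\OO_Z)$ is finitely generated.
\end{prop}

\begin{proof}
The variety $Z$ is smooth. Let $\bar Z$ be a smooth completion. The restriction
$H^1(\bar Z,\C)\to H^1(Z,\C)=0$ is injective, so $H^1(\bar Z,\OO)=0$ by Hodge
theory. Hence $\Pic\bar Z$ and its quotient $\Pic Z$ are finitely generated.
By the Kummer sequence, $\Pic Z/m\Pic Z$ embeds in $H^2(Z,\mathbf Z/m)=0$ for
every $m\geq1$. So $\Pic Z=0$.

The complement of a nonempty affine open subset of $Z$ is empty or of pure
codimension one \cite[Satz 1.12.1]{Br}. It is therefore the zero set of a
regular function. Thus $Z$ is covered by affine sets of the form $Z_f$ and is
quasi-affine \cite[Satz 1.3.4]{Br}. The last assertion is the criterion used in
Theorem \ref{nonaffine}.
\end{proof}

\begin{ex}
Let $\bar X$ be a smooth projective completion of $X_{n,E}$ whose boundary is
a divisor. It is a rational compactification of $\C^n$. Its boundary is not
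the support of an effective ample divisor, and this remains so after any
blow-up with centre in the boundary, since otherwise $X_{n,E}$ would be affine.
On the other hand the ideal $(x,y,z)$ of $\Sigma$ has superheight one, and
every closed surface in $X_{n,E}$ is affine, by Theorem \ref{stein} and
\cite[4.3.1 and 4.3.5]{Br}. The superheight criterion thus fails even for
varieties that cannot be distinguished analytically from affine space.
\end{ex}

\section*{Problems and open questions}

\noindent
1) Is there a non-affine algebraic structure on $\C^n$ for $n=3$, $4$ or $5$?

\medskip\noindent
2) Is $Y\an$ biholomorphic to $\C^5$? If so, the Main Theorem holds for $n=5$.
If not, then $Y\an\times\C\cong\C^6$ shows that $\C^5$ fails holomorphic
cancellation.

\medskip\noindent
3) Is an affine variety which is biholomorphic to $\C^n$ isomorphic to $\A^n$?
Every principal $\mathbf G_a$-bundle over $Y$ has a total space biholomorphic
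to $\C^6$. Those total spaces which are affine provide test cases.

\medskip\noindent
4) Is every variety which is biholomorphic to $\C^n$ rational?

\end{document}
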